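# A local Shimura correspondence for the discrete series of tame covering groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tilde G$ be a tame $n$-fold cover of a semisimple $p$-adic group $G$, with $n$ very good for $G$. For $\mathrm{Sp}_{2r}$ this means that $n$ is odd. We construct a canonical bijection between the genuine discrete series of $\tilde G$ and the discrete series of $G$. It is characterized by a character identity and preserves formal degrees. There is no restriction on the depth, and none on $p$ beyond tameness. For split $G$ the bijection preserves supercuspidality, and Whittaker models of genuine supercuspidal representations are unique. When $n$ is prime to the order of the Weyl group, we obtain the sharp bound for the Whittaker dimension of every irreducible genuine representation.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$, and let $n\mid q-1$. Let $G$ be the group of $F$-points of a connected reductive group, and let
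$$1\to\mu_n\to\tilde G\to G\to 1$$
be a topological central extension, with $\mu_n\subset\mathbb C^\times$. A representation is *genuine* if $\mu_n$ acts tautologically. For $g\in G$, the element $\tilde g^{\,n}$ does not depend on the lift $\tilde g$.

### Previous results

Gao and Weissman [GW], following Blondel [Bl], computed the dimension of the space $\mathrm{Wh}_\psi(\pi)$ of Whittaker functionals for genuine supercuspidal representations of depth zero. They found that it is at most one when $G$ is semisimple. They expected such dimensions to be explained by a theory of $L$-packets for covers.

A parametrization of the whole discrete series is known for Kazhdan–Patterson covers of $\mathrm{GL}_r$ (Flicker–Kazhdan [FK], revisited by Zou [Z1], who also computes Whittaker dimensions). It is also known for the double cover of $\mathrm{Sp}_{2r}$ (Gan–Savin [GS]).

For general groups, the results known to me concern special families. Principal series blocks are compared with those of linear groups in [Sa, Wa]. Formal degrees and Whittaker dimensions of Iwahori-spherical representations are studied in [DGW, GGK]. Le and Zhao [LZ] recently constructed depth-zero supercuspidal $L$-packets for tame covers of unramified groups.

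### New results

Let $\Phi$ be the absolute root system of $G$ and $W$ its Weyl group. Call $n$ **very good** for $G$ if it is prime to the index of connection of $\Phi$, to the coefficients of the highest roots, and to the order of the image of $\mathrm{Gal}(\bar F/F)$ in $\mathrm{Aut}(\Phi)/W$. For split groups the condition is as follows.

| Type | $A_{k-1}$ | $B,C,D$ | $G_2,F_4,E_6,E_7$ | $E_8$ |
|---|---|---|---|---|
| $n$ is prime to | $k$ | $2$ | $6$ | $30$ |

Write $\Theta_\pi$ for the character and $d(\pi)$ for the formal degree. Write $\mathrm{Irr}_2$ for the set of discrete series representations, always genuine in the case of $\tilde G$.

**Theorem A.** *Let $G$ be semisimple and $n$ very good. There is a unique bijection $\mathrm{Sh}:\mathrm{Irr}_2(\tilde G)\to\mathrm{Irr}_2(G)$ such that*
$$\Theta_{\mathrm{Sh}(\pi)}(g)=\Theta_\pi(\tilde g^{\,n})\tag{1}$$
*for all elliptic regular $g\in G$. It satisfies $d(\mathrm{Sh}(\pi))=d(\pi)$.*

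**Theorem B.** *Assume in addition that $G$ is split. Then $\pi$ is supercuspidal if and only if $\mathrm{Sh}(\pi)$ is. In that case (1) holds for every regular $g$ lying in a compact subgroup of pro-order prime to $n$. The coefficients of the local character expansions then satisfy $c_{\mathcal O}(\pi)=c_{n\mathcal O}(\mathrm{Sh}(\pi))$, and for every generic character $\psi$,*
$$\dim\mathrm{Wh}_\psi(\pi)=\dim\mathrm{Wh}_{\psi^n}(\mathrm{Sh}(\pi))\le 1 .$$

For a Brylinski–Deligne cover we use the notation $Y$, $B_Q$ and $Y_{Q,n}=\{y\in Y: B_Q(y,Y)\subset n\mathbb Z\}$ of [GW].

**Theorem C.** *Let $\tilde G$ be a Brylinski–Deligne cover of a split reductive group, with $\gcd(n,|W|)=1$.*

1. *Every $\psi$-generic genuine irreducible supercuspidal $\pi$ has $\dim\mathrm{Wh}_\psi(\pi)=[Y^W:Y^W\cap Y_{Q,n}]$.*
2. *Every genuine irreducible $\pi$ has $\dim\mathrm{Wh}_\psi(\pi)\le[Y:Y_{Q,n}]$, and this bound is attained.*

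Theorem A transports any local Langlands correspondence for the discrete series of $G$ to $\tilde G$. Here is the symplectic case. It is the only statement that uses Arthur's classification [A2], and it inherits the standing hypotheses of that work.

**Corollary D.** *Let $G=\mathrm{Sp}_{2r}(F)$, let $n$ be odd, and fix $\psi$. Then $\mathrm{Irr}_2(\tilde G)$ is in bijection with the pairs $(\varphi,\eta)$, where $\varphi:W_F\times\mathrm{SL}_2(\mathbb C)\to\mathrm{SO}_{2r+1}(\mathbb C)$ is a discrete parameter and $\eta$ is a character of its centralizer $S_\varphi$. The packets are stable on the elliptic set, and formal degrees are given by the Hiraga–Ichino–Ikeda formula. If $\pi(\varphi,\eta)$ is supercuspidal, then $\dim\mathrm{Wh}_\psi(\pi(\varphi,\eta))$ is $1$ for $\eta=1$ and $0$ otherwise.*

### Method and limits

Matching conjugacy classes by $n$-th powers goes back to Flicker and Kazhdan. For very good $n$ it gives an isometry between spaces of elliptic class functions. The main point is to show that this isometry is *integral*. We do so by viewing it as an Adams operation on stabilizers of facets in the building. No construction of representations and no comparison of global trace formulas is needed. Theorem B uses, in addition, congruences between $\tilde G$ and $G$ at the primes dividing $n$.

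We do not treat $p\mid n$, or degrees that are not very good. Already for the double cover of $\mathrm{SL}_2$ the correspondence has a different shape. We do not compute the exact Whittaker dimension of non-supercuspidal discrete series, and we do not compare our parametrization with that of [LZ].

## 2. Preliminaries

Until the end of §5, $G$ is semisimple and $n$ is very good. Let $\mathbb Z_{(n)}$ be the ring of rational numbers with denominator prime to $n$.

### 2.1. Harmonic analysis

All Haar measures give open pro-$p$ subgroups a volume in $p^{\mathbb Z}$. In a cover, the preimage of a set has the volume of that set. We write $i_P$ and $r_P$ for normalized induction and Jacquet functors, and $e_K$ for averaging over a compact group $K$. The Bernstein decomposition, the theory of Jacquet modules and intertwining operators, the Plancherel formula and the local theory of characters all hold for covers [L1, FP].

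For class functions on the elliptic regular set of $G$, or genuine ones on $\tilde G$, put
$$\langle\theta,\theta'\rangle=\sum_S|N_G(S)/S|^{-1}\int_S|D(t)|\,\theta(t)\overline{\theta'(t)}\,dt .$$
Here $S$ runs over the conjugacy classes of anisotropic maximal tori, and in this formula $\mathrm{vol}(S)=1$.

Test functions on $\tilde G$ are anti-genuine. A test function $f$ is *cuspidal* if its non-elliptic regular orbital integrals vanish. For elliptic $g$ put $O(f)(g)=\int_Gf(x^{-1}gx)\,dx$. A cuspidal $f$ has trace zero on properly induced representations, so the Weyl and Plancherel formulas give
$$\mathrm{tr}\,\pi(f)=\langle\Theta_\pi,\overline{O(f)}\rangle,\qquad f(1)=\sum_{\pi\in\mathrm{Irr}_2}d(\pi)\,\mathrm{tr}\,\pi(f).\tag{2}$$

Every $\pi\in\mathrm{Irr}_2$ has a *pseudo-coefficient*. This is a cuspidal $f$ with $O(f)=\overline{\Theta_\pi}$, whose trace is $1$ on $\pi$ and $0$ on all other irreducible tempered representations. In particular the $\Theta_\pi$, $\pi\in\mathrm{Irr}_2$, are orthonormal, and $f(1)=d(\pi)$.

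For $G$ see [Ka]. For $\tilde G$ the usual deduction applies. The trace Paley–Wiener theorem [L2] gives $f$ with the stated traces, and the density theorem [L1] shows that it is cuspidal. The local trace formula [L1], applied to $f$ and a function supported on the elliptic regular set, gives $O(f)=\overline{\Theta_\pi}$.

We use three further results.

**(F1)** (Schneider–Stuhler [SS, §III.4].) Let $V$ be a representation of $G$ of finite length. Let $x$ run over representatives of the orbits of facets of the building, with stabilizer $G_x$ and orientation character $\epsilon_x$. Let $U_x\subset G_x$ be the open normal pro-$p$ subgroups of [SS] of any sufficiently large level, and let $\chi_{V,x}$ be the character of $G_x$ on $V^{U_x}$. Then
$$f_V=\sum_x(-1)^{\dim x}\,\mathrm{vol}(G_x)^{-1}\epsilon_x\overline{\chi_{V,x}}$$
is cuspidal, and $O(f_V)=\overline{\Theta_V}$. We extend this linearly to virtual representations.

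**(F2)** (Dat–Helm–Kurinczuk–Moss [DHKM, §1].) Over a noetherian $\mathbb Z[1/p]$-algebra, the Jacquet functors of the *linear* group $G$ preserve admissibility.

**(F3)** (Casselman; also valid for covers.) Let $K=K^-K^0K^+$ be an open pro-$p$ subgroup with Iwahori factorization relative to $P=MN$. Let $a$ be central in the Levi subgroup and strictly contract $N$, and put $T_a=e_Kae_K$. Then $T_a^k=T_{a^k}$. For admissible $V$, the nonzero eigenvalues of $T_a$ on $V^K$ are, with multiplicity, the eigenvalues of $a$ on $(V_N)^{K^0}$.

### 2.2. The $n$-th power map

Let $G'$ be the set of elements of $G$ that lie in a compact subgroup of pro-order prime to $n$. A compact element $g$ normalizes arbitrarily small open pro-$p$ subgroups $K$, and $gK$ is then contained in $G'$ or disjoint from it. So $G'$ is open, closed and invariant under conjugation.

Each $g\in G'$ has a unique lift $s(g)$ of pro-order prime to $n$. By Schur–Zassenhaus, $s$ is a homomorphism on every compact subgroup of pro-order prime to $n$. We identify such subgroups with their lifts. Note that $s(g^n)=\tilde g^{\,n}$.

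The map $g\mapsto g^n$ is a conjugation-equivariant homeomorphism of $G'$, taking $gK$ onto $g^nK$. Moreover $g$ and $g^n$ generate the same closed subgroup. Hence they have the same centralizer, and $|D(g)|=|D(g^n)|$.

**Lemma 2.1.** *Let $\Phi$ be a reduced root system with coroot lattice $Y$, and let $\Gamma\subset\mathrm{Aut}(\Phi)$. Suppose that $m$ is prime to the index of connection, to the coefficients of the highest roots, and to $[\Gamma:\Gamma\cap W]$. Then $Y^\Gamma\to(Y/mY)^\Gamma$ is surjective.*

*Proof.* Let $y\in Y$ be fixed modulo $m$. The affine maps $u\mapsto y/m+\gamma(u-y/m)$, for $\gamma\in\Gamma$, have translation part in $Y$. So they preserve the affine Coxeter complex and the facet containing $y/m$. Those with $\gamma\in W$ lie in the affine Weyl group and fix this facet pointwise.

Let $b$ be the barycentre of the orbit of a vertex of the facet. The size of this orbit divides $[\Gamma:\Gamma\cap W]$. By the hypotheses on $m$, we have $cb\in Y$ for some integer $c$ prime to $m$. Since $b-y/m$ is $\Gamma$-fixed, $cy-mcb$ lies in $Y^\Gamma$, and it lifts the class of $cy$. ∎

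**Lemma 2.2.** *Every anisotropic maximal torus $S$ of $G$ is contained in $G'$.*

*Proof.* Let $\ell\mid n$ be prime. The group $S$ is compact with an open pro-$p$ subgroup, so it suffices to show that it has no $\ell$-torsion. As $\mu_\ell\subset F$, this torsion is $(X_*(S)/\ell)^\Gamma$, where $\Gamma$ is the image of the Galois group. The coroot lattice has index prime to $\ell$ in $X_*(S)$ and has no nonzero $\Gamma$-invariants. Apply Lemma 2.1. ∎

It follows that $(\Psi\theta)(g)=\theta(\tilde g^{\,n})$ defines an **isometry** $\Psi$ from genuine elliptic class functions on $\tilde G$ onto elliptic class functions on $G$.

## 3. A character formula for linear groups

This section involves no covers. Fix a prime $\ell\mid n$ and an isomorphism $\mathbb C\cong\bar{\mathbb Q}_\ell$. Let $O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell^{\rm ur}$.

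Call a representation $V$ of finite length *integral* if $V=L\otimes_O\mathbb C$ for a stable $O$-submodule $L$ such that $L^K$ is finitely generated for all open $K$. This property passes to subrepresentations, to parabolic inductions, and to inductions from subgroups of finite index.

**Lemma 3.1.** *The complexified Grothendieck group of a reductive $p$-adic group is spanned by representations $i_Q(\tau\otimes\chi)$, with $\chi$ unramified and $i_Q\tau$ unitary and integral.*

*Proof.* We first recall why a discrete series representation $\delta$ of a semisimple group $H$ is integral. By [BH] there is a tower of torsion-free cocompact lattices $\Gamma\subset H$, normal in the first one and with trivial intersection. The trace formula for the function $f_\delta$ of (F1) reads
$$\sum_\pi m_\Gamma(\pi)\langle\Theta_\pi,\Theta_\delta\rangle=\mathrm{vol}(\Gamma\backslash H)\,d(\delta).$$
Only the finitely many $\pi$ with the cuspidal support of $\delta$ contribute. If $\pi$ is not square-integrable, then $m_\Gamma(\pi)/\mathrm{vol}(\Gamma\backslash H)\to0$ by the argument of DeGeorge–Wallach [DW]. Hence $\delta$ occurs in some $C^\infty(\Gamma\backslash H)$, which has the admissible lattice $C^\infty(\Gamma\backslash H,O)$.

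Restricting to the product of the centre and the derived group, we see that a discrete series representation of a reductive group is integral if its central character has finite order.

By the Langlands classification and [A1, §2], the Grothendieck group is spanned by the $i_Q(\tau\otimes\chi)$ with $\tau$ elliptic tempered. After a twist, $\tau$ has central character of finite order. By [A1, Proposition 2.1], $\tau$ is a summand of a representation induced from a discrete series $\sigma$ of a Levi subgroup $M$. Moreover $\sigma$ is fixed by a Weyl element whose fixed space in $\mathfrak a_M$ is $\mathfrak a_Q$. So the central character of $\sigma$ also has finite order. Thus $\sigma$, $\tau$ and $i_Q\tau$ are integral. ∎

By the induced character formula and the geometric lemma, the characters of $i_Q(\tau\otimes\chi)$ and of its Jacquet modules do not depend on $\chi$ at compact elements. In the next two statements we may therefore assume that $V$ is unitary and integral.

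**Lemma 3.2.** *Let $V$ have finite length. On compact elements of a Levi subgroup $M$, the character of $r_PV$ does not depend on the parabolic $P$ with Levi factor $M$.*

*Proof.* Passing through adjacent parabolics and using transitivity, we reduce to two opposite parabolics in a reductive group. For unitary $V$, Casselman's pairing gives $(r_PV)^\vee\cong\overline{r_{\bar P}V}$. On compact elements, the contragredient and the complex conjugate of an admissible representation have the same character. ∎

The next result is a $p$-adic analogue of Curtis's formula for finite reductive groups. Its proof is in the spirit of the Smith theory of [TV].

**Proposition 3.3.** *Let $y\in G\setminus G'$ be compact and regular. There is a proper parabolic $P=MN$ with $y\in M$ such that $\Theta_V(y)=\Theta_{r_PV}(y)$ for all $V$ of finite length.*

*Proof.* Choose $\ell\mid n$ dividing the pro-order of $y$. The $\ell$-part $Z$ of $\overline{\langle y\rangle}$ is a nontrivial finite cyclic group. Let $z\in Z$ have order $\ell$.

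The connected centralizer $G_z^\circ$ has a maximal torus that is anisotropic modulo its centre, and this torus contains $z$. By Lemma 2.2, the maximal split central torus of $G_z^\circ$ is nontrivial. Its centralizer $M$ is a proper Levi subgroup containing $G_z^\circ$, and hence containing $y$. Choose $P=MN$. Then $z$ centralizes no nontrivial element of $N$ or of the opposite radical.

Choose a Moy–Prasad subgroup $K=K^-K^0K^+$ normalized by $y$, so small that the two character values are the traces of $y$ on $V^K$ and $(V_N)^{K^0}$. Let $L\subset V$ be an admissible $O$-lattice, and put $L(N)=\ker(L\to L_N)$. It suffices to prove that
$$X=L^K\cap L(N)$$
is flat over the local ring $O[Z]$. Indeed, each eigenspace in $X$ of the prime-to-$\ell$ part of $y$ is then free over $O[Z]$, so $y$ has trace zero on $X$.

Let $H$ be a compact pro-$p$ subgroup normalized by $Z$, on which $z$ has no nontrivial fixed point. By coprime action and Brauer's permutation lemma, $z$ fixes no nontrivial irreducible character of $H$. So $Z$ permutes the nontrivial $H$-isotypic components of $L$ freely. Therefore $(1-e_H)L$ is flat over $O[Z]$. This has two consequences.

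* The module $F_1=(e_{K^0K^+}-e_K)L$ is a direct summand of $L$ contained in $(1-e_{K^-})L$. So it is flat.
* The module $L(N)$ is an increasing union of modules $(1-e_H)L$ with $H\subset N$. So it is flat, and so is its summand $F_2=L(N)^{K^0K^+}$.

Next, $L^K\to(L_N)^{K^0}$ is surjective. To see this, let $I$ be its image and let $a$ be as in (F3). Then $(L_N)^{K^0}$ is the increasing union of the $a^{-k}I$. It is finitely generated by (F2), so it equals some $a^{-k}I$, and hence equals $I$.

Thus $L^{K^0K^+}=L^K\oplus F_1=L^K+F_2$. This gives an exact sequence $0\to X\to F_2\to F_1\to0$, and so $X$ is flat. ∎

## 4. A projector with denominators prime to $n$

**Proposition 4.1.** *Let $V$ be a representation of $G$ of finite length. There is a virtual representation $V^0$ with coefficients in $\mathbb Z_{(n)}$ whose character equals $\Theta_V$ on the elliptic set and vanishes at all compact regular elements outside $G'$.*

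We combine the operators $i_Pr_P$ of [BDK] with the permutation representations studied by Sommers [So].

*Proof.* Let $W_0$ be the relative Weyl group, $\Delta$ the set of relative simple roots, and $Y_0$ the coroot lattice of the reduced relative root system. By Tits's tables, $n$ is very good for that root system too. Inner type $A_{k-1}$ gives $A_{j-1}$ with $j\mid k$. The other classical types give $B$, $C$ or $D$, and $n$ is odd. The non-split exceptional and trialitarian types give $G_2$ or $F_4$, and $n$ is prime to $6$.

Let $m$ be a power of $n$. By Lemma 2.1, the stabilizers in the $W_0$-set $Y_0/mY_0$ are parabolic subgroups, and $W_I$ has $m^{|\Delta\setminus I|}$ fixed points for $I\subset\Delta$. Write
$$Y_0/mY_0=\sum_Jk_J(m)\,[W_0/W_J],$$
where $J$ runs over representatives of the conjugacy classes of parabolic subgroups. Then
$$\sum_Jk_J(m)\,\big|(W_0/W_J)^{W_I}\big|=m^{|\Delta\setminus I|}.\tag{3}$$
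This system is triangular with nonzero diagonal. So $k_J$ is a polynomial with rational coefficients, and $k_\Delta=1$.

Put $c_J=k_J(0)$. For every $\ell\mid n$, this is the $\ell$-adic limit of the integers $k_J(n^i)$. Hence $c_J\in\mathbb Z_{(n)}$. Define
$$V^0=\sum_Jc_J\,i_{P_J}r_{P_J}V .$$
Properly induced characters vanish on the elliptic set, so $\Theta_{V^0}=\Theta_V$ there.

Let $I\ne\Delta$. By (3) at $m=0$, the virtual $W_I$-set $\sum c_J[W_0/W_J]$ has zero fixed points under every parabolic subgroup of $W_I$. All its stabilizers are parabolic, so it is zero.

By the geometric lemma, $r_{P_I}i_{P_J}r_{P_J}V$ is a sum over the $W_I$-orbits in $W_0/W_J$. The term of an orbit is induced from a Jacquet module of $V$ for the Levi subgroup attached to its stabilizer. By Lemma 3.2, the character of this term on compact elements depends only on the isomorphism class of the orbit.

So every proper Jacquet module of $V^0$ has character zero on compact elements. Now apply Proposition 3.3. ∎

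## 5. Proof of Theorem A

For test functions $f$ on $G$ and $\phi$ on $\tilde G$, define
$$f^\sharp(\zeta\tilde g^{\,n})=\zeta^{-1}f(g),\qquad\phi^\flat(g)=\phi(\tilde g^{\,n})\qquad(g\in G',\ \zeta\in\mu_n),$$
and extend both by zero. By §2.2 these are test functions. Both operations preserve cuspidality and the value at $1$. On the elliptic set, $\Psi O(f^\sharp)=O(f)$ and $O(\phi^\flat)=\overline{\Psi\overline{O(\phi)}}$, where $\Psi$ denotes evaluation at $\tilde g^{\,n}$.

For $\pi\in\mathrm{Irr}_2(\tilde G)$ and $\delta\in\mathrm{Irr}_2(G)$, put
$$a(\pi,\delta)=\langle\Psi\Theta_\pi,\Theta_\delta\rangle .$$

**Step 1: $a(\pi,\delta)$ is an integer.** Let $V$ be either $\delta$ or the virtual representation $\delta^0$ of Proposition 4.1. By (2) and (F1), $a(\pi,\delta)=\mathrm{tr}\,\pi(f_V^\sharp)$. Put $\bar G_x=G_x/U_x$ and
$$\beta_x(g)=\mathrm{tr}(\tilde g^{\,n}\mid\pi^{U_x}).$$
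This is the $n$-th Adams operation applied to a character of the finite group $\tilde G_x/U_x$. It is therefore a virtual character. Being $\mu_n$-invariant, it is a virtual character of $\bar G_x$.

Let $1'$ be the indicator function of the elements of $\bar G_x$ of order prime to $n$. The $n$-th power map permutes these elements, so
$$a(\pi,\delta)=\sum_x(-1)^{\dim x}\,\big(\beta_x,\ 1'\epsilon_x\chi_{V,x}\big)_{\bar G_x},\tag{4}$$
with the usual inner product of class functions on a finite group.

First take $V=\delta$. By Brauer's characterization of characters, $n^k1'$ is a virtual character for large $k$. So (4) lies in $\mathbb Z[1/n]$.

Next take $V=\delta^0$. The value $\chi_{V,x}(g)$ is the average of $\Theta_V$ over $gU_x$, so it vanishes for $g\notin G'$. The factor $1'$ can therefore be dropped, and (4) lies in $\mathbb Z_{(n)}$.

Since $\mathbb Z[1/n]\cap\mathbb Z_{(n)}=\mathbb Z$, Step 1 follows.

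**Step 2: the bijection.** Both families $\{\Psi\Theta_\pi\}$ and $\{\Theta_\delta\}$ are orthonormal. By Bessel's inequality and Step 1, each row and each column of the matrix $a$ has at most one nonzero entry, and such an entry is $\pm1$.

Apply (2) to $f_\delta^\sharp$, and to $\phi^\flat$ for a pseudo-coefficient $\phi$ of $\pi$. We obtain
$$d(\delta)=\sum_\pi d(\pi)\,a(\pi,\delta),\qquad d(\pi)=\sum_\delta d(\delta)\,a(\pi,\delta).$$
Formal degrees are positive. So $a$ is a permutation matrix, and matched representations have equal formal degrees.

If $a(\pi,\delta)=1$, equality in Cauchy–Schwarz gives $\Psi\Theta_\pi=\Theta_\delta$ almost everywhere. Both sides are locally constant, so (1) holds. Uniqueness follows from orthonormality. ∎

**Corollary 5.1.** *Every $\pi\in\mathrm{Irr}_2(\tilde G)$ has $d(\pi)\in\mathbb Z_{(n)}$.*

*Proof.* With $\delta=\mathrm{Sh}(\pi)$, we have
$$d(\pi)=f_{\delta^0}(1)=\sum_x(-1)^{\dim x}\frac{\chi_{\delta^0,x}(1)}{|\bar G_x|\,\mathrm{vol}(U_x)} .$$
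Let $\ell\mid n$, and let $R$ be a Sylow $\ell$-subgroup of $\bar G_x$. Since $\chi_{\delta^0,x}$ vanishes on $R\setminus\{1\}$, we get $\chi_{\delta^0,x}(1)/|R|=(\chi_{\delta^0,x},1)_R\in\mathbb Z_{(n)}$. ∎

For any character $\varepsilon$ of $\mu_n$, an *$\varepsilon$-representation* is one on which $\mu_n$ acts by $\varepsilon$. It is a genuine representation of the pushout of $\tilde G$ along $\varepsilon:\mu_n\to\mu_n$. So results about genuine representations apply to it as well.

## 6. Congruences between supercuspidal representations

In this section $G$ is split reductive and $n$ is very good for its derived group. Fix a prime $\ell\mid n$ and identify $\mathbb C$ with $\bar{\mathbb Q}_\ell$, with valuation $v$. Now $O$ denotes the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$, and $\mathfrak m$ its maximal ideal.

Let $\rho$ be an irreducible representation with compactly supported coefficients. Embedding it in the regular representation and taking $O$-valued functions gives it an admissible lattice. Choose a primitive vector $\xi$ of the lattice and an integral smooth functional $\xi^\vee$ with $\langle\xi,\xi^\vee\rangle=1$. Then
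$$c_\rho(g)=\langle\rho(g^{-1})\xi,\xi^\vee\rangle\ \text{ is $O$-valued},\qquad c_\rho*c_\rho=d(\rho)^{-1}c_\rho .\tag{5}$$
In particular $v(d(\rho))\le0$. In the same way, a supercuspidal representation with central character of finite order has an admissible lattice.

The next two lemmas use $\ell$-adic sizes of exponents, an idea due to Dat [Da]. Let $A_M$ be the split centre of a Levi subgroup $M$, and let $\varpi$ be a uniformizer. For an irreducible representation $\sigma$ of $\tilde M$ with central character $\omega_\sigma$, define $\lambda_\sigma\in\mathfrak a_M^*$ by
$$\lambda_\sigma(y)=v\big(\omega_\sigma(\widetilde{y(\varpi)}^{\,n})\big),\qquad y\in X_*(A_M).$$

**Lemma 6.1.** *Let $P,P'$ be adjacent parabolics with Levi factor $M$, separated by the wall of a root $\alpha$. If $\sigma$ is supercuspidal and $\lambda_\sigma(\alpha^\vee)\ne0$, then $i_P\sigma\cong i_{P'}\sigma$.*

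*Proof.* The standard intertwining operators in both directions are regular at $\sigma$, because a pole would force $\sigma$ to be fixed by the reflection in $\alpha$. Their composite is a scalar $j(\sigma)$, and we must show that it is nonzero.

The two integrals take place in one almost simple factor of the Levi subgroup attached to the wall. Pull back to the simply connected form of that factor, and replace $\sigma$ by a constituent of its restriction. We may thus assume that $G$ is simply connected and almost simple, and that $M$ is maximal. We must show that $j(\sigma)=0$ implies $\lambda_\sigma=0$.

*Type $A$.* By Moore [Mo], the cover of $\mathrm{SL}_k(F)$ comes by restriction and pushout from a tame Kazhdan–Patterson cover of $\mathrm{GL}_k(F)$. A zero of $j$ is a point of reducibility. For these covers, reducibility occurs only when $\sigma$ is built from a pair $\rho$, $\rho|\det|^{\pm s(\rho)}$ [KLZ]. The number $s(\rho)$ is rational, by Zou's computation [Z1]; see also [Z2]. Since $v(q)=0$, we get $\lambda_\sigma=0$.

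*Other types.* Here $n$ is still very good, and $\ell$ is odd. We may assume that $j$ is not constant on the orbit of $\sigma$ under unramified twists. By Flikkema–Solleveld [FS], this orbit has a base point $\sigma_0$ and a coordinate $X$ such that
$$j(X)=c\,\frac{(1-q_1X)(1-q_1X^{-1})(1+q_2X)(1+q_2X^{-1})}{(1-X^2)(1-X^{-2})},\qquad q_1,q_2\ge1 .\tag{6}$$
The point $\sigma_0$ can be taken fixed by the nontrivial Weyl element, so its central character has finite order. We must prove that $v(x)=0$ for each zero $x$ of $j$.

*(a) The Taylor series of $j$ lies in $O[[X]]$.* Let $t$ be the value of the unramified twist on a generator of $M/M^1\cong\mathbb Z$, chosen so that $X$ is a positive power of $t$. Use the compact picture with a lattice in $\sigma_0$. At a fixed level, the matrix entries of each intertwining operator are rational in $t$, and their poles in $\mathbb C^\times$ are roots of unity. Their Laurent expansions at $0$ or at $\infty$ are given by the defining integrals, so have coefficients in $O$.

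Multiplication by $(1-t^b)^b$, for suitable $b$, therefore turns these entries into elements of $O[t^{\pm1}]$. So $(1-t^b)^{2b}j\in O[t^{\pm1}]$. By (6), $j$ is regular at $0$, and (a) follows.

*(b) Each zero $x$ satisfies $v(xj'(x))\le0$.* Take $K$ and $a$ as in (F3), with $\sigma_0^{K^0}\ne0$. Replacing $a$ by a power, and $X$ by $X^{-1}$ if necessary, we may assume that $a$ acts on the point $X$ of the orbit by $X^h$, with $h>0$. Let $e_{\mathfrak s}$ be the Bernstein idempotent of the block of $(M,\sigma_0)$. Since $e_{\mathfrak s}e_K$ has compact support, $(e_{\mathfrak s}T_{a^k})(1)=0$ for large $k$.

Apply the Plancherel formula to $e_{\mathfrak s}T_{a^k}$. Up to a power of $p$, the continuous part has density $\frac12j^{-1}$ with respect to the Plancherel measure of $\tilde M$ on the unitary orbit. That measure has total mass $d(\sigma^1)$, where $\sigma^1$ is a constituent of the multiplicity-free restriction $\sigma_0|_{\tilde M^1}$. Use (F3) and the symmetry $j(X)=j(X^{-1})$, and divide by $\delta_P(a)^{k/2}\dim\sigma_0^{K^0}$. For large $k$ we get
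$$0=\sum_id_i\,y_i^k+p^m\,d(\sigma^1)\oint_{|X|=1}\frac{X^{hk}}{j(X)}\,\frac{dX}{2\pi iX}.$$
The finite sum comes from the Jacquet modules of the discrete series in the block, and each $d_i$ is a formal degree.

The integral equals $\sum_xx^{hk}/(xj'(x))$, summed over the zeros with $|x|<1$. Two such zeros can have the same $h$-th power only if $q_1=q_2$, and then their residues agree. Compare coefficients of the exponential functions of $k$. We find that $p^md(\sigma^1)/(xj'(x))$, or twice it, is minus a sum of formal degrees. Corollary 5.1 and (5) now give
$$v(xj'(x))\le v(d(\sigma^1))\le0 .$$
By symmetry this also holds for the zeros with $|x|>1$.

If $v(x)\ne0$, we may assume $v(x)>0$ by symmetry. Then (a) gives $v(xj'(x))>0$, contradicting (b). ∎

**Lemma 6.2.** *Let $V$ be an irreducible representation of $\tilde G$. Suppose that for all proper $P$, and all $K,a$ as in (F3), every nonzero eigenvalue of $T_a$ on $V^K$ has positive valuation. Then $V$ is supercuspidal.*

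*Proof.* Otherwise $V\subset i_P\sigma$, with $P=MN$ proper and $\sigma$ supercuspidal. By Frobenius reciprocity and (F3), $\lambda=\lambda_\sigma$ is positive on the chamber in $\mathfrak a_M$ of every $P'$ with $V\subset i_{P'}\sigma$. In particular $\lambda\neq0$.

Identify $\mathfrak a_M^*$ with $\mathfrak a_M$ by an invariant inner product. Let $u$ be a small vector in the chamber of $P$, and let $P'$ be the parabolic whose chamber contains $-\lambda+u$. No wall separating $P$ from $P'$ contains $\lambda$. So $i_P\sigma\cong i_{P'}\sigma$ by Lemma 6.1. But $\lambda(-\lambda+u)<0$, a contradiction. ∎

The next proposition is an analogue of Brauer's theory of blocks of defect zero. Let $C$ be a central subgroup of $\tilde G$ that maps isomorphically onto a discrete cocompact subgroup of the centre of $G$.

**Proposition 6.3.** *Assume that all irreducible supercuspidal representations of $\tilde G/C$ have formal degree in $\mathbb Z_{(n)}$. Let $\varepsilon,\varepsilon'$ be characters of $\mu_n$, and let $\pi$ be an irreducible supercuspidal $\varepsilon$-representation of $\tilde G/C$. Then there is an irreducible supercuspidal $\varepsilon'$-representation $\pi'$ of $\tilde G/C$ such that $\pi|_R\cong\pi'|_R$ for every compact open subgroup $R\subset G$ of pro-order prime to $n$.*

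*Proof.* Treating the primes dividing $n$ one at a time, we may assume that $\varepsilon'/\varepsilon$ has $\ell$-power order. Let $\mathcal H$ and $\mathcal H'$ be the Hecke algebras of $O$-valued functions on $\tilde G/C$ transforming by $\varepsilon^{-1}$ and $\varepsilon'^{-1}$. Since $\varepsilon\equiv\varepsilon'\pmod{\mathfrak m}$, we have $\mathcal H/\mathfrak m=\mathcal H'/\mathfrak m$.

By (5) and the hypothesis, $e=d(\pi)c_\pi$ is an idempotent of $\mathcal H$. The module $L=\mathcal He$ is an admissible lattice in $\pi$, and $eL$ has rank one. Choose an open pro-$p$ subgroup $K_1$ under which $e$ is bi-invariant.

For $K\subset K_1$, let $\hat{\mathcal H}'_K$ be the $\mathfrak m$-adic completion of $e_K\mathcal H'e_{K_1}$. Lift the reduction of $e$ to an idempotent $e'$ of the complete algebra $\hat{\mathcal H}'_{K_1}$. Put
$$L'=\bigcup_K\hat{\mathcal H}'_Ke' .$$
This is a smooth $\varepsilon'$-representation with $L'/\mathfrak m=L/\mathfrak m$. Each $L'^K=\hat{\mathcal H}'_Ke'$ is complete and torsion-free with finite-dimensional reduction, so it is free of finite rank. By Nakayama's lemma, $e'$ generates $L'$.

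Hence $\pi'=L'\otimes_O\mathbb C$ is admissible of finite length. Its endomorphism algebra embeds in $e'\pi'$, which is one-dimensional.

Every $T_a$ is nilpotent on $L^K$, since $\pi$ is supercuspidal. So it is nilpotent modulo $\mathfrak m$ on $L'^K$. By Lemma 6.2, all subquotients of $\pi'$ are supercuspidal. As $\tilde G/C$ has compact centre, $\pi'$ is semisimple, and therefore irreducible.

Finally, let $K$ be normal in $R$. Then $L^K$ and $L'^K$ have isomorphic reductions as modules for $R/K$. This group has order prime to $\ell$, so they are isomorphic. ∎

## 7. Proofs of the remaining results

We use the theorem of Rodier and Mœglin–Waldspurger, extended to covers in every residue characteristic by Patel [Pa]. It states that $\dim\mathrm{Wh}_\psi(\pi)=c_{\mathcal O_\psi}(\pi)$, where $\mathcal O_\psi$ is the regular nilpotent orbit attached to $\psi$.

### Proof of Theorem B

By Corollary 5.1, Proposition 6.3 applies with $C=1$. Given a genuine supercuspidal $\pi$, it provides a supercuspidal representation $\rho$ of $G$ with $\Theta_\rho(g)=\Theta_\pi(s(g))$ for regular $g\in G'$.

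Choose $\gamma\in\mathrm{Aut}(\mathbb C)$ that raises all roots of unity of order prime to $n$ to the $n$-th power. The conjugate $\rho^\gamma$ is supercuspidal, and for regular $g\in G'$,
$$\Theta_{\rho^\gamma}(g)=\Theta_\rho(g^n)=\Theta_\pi(\tilde g^{\,n}).$$
So $\mathrm{Sh}(\pi)=\rho^\gamma$, and (1) holds on all regular elements of $G'$.

Conversely, let $\delta$ be a supercuspidal representation of $G$. Proposition 6.3, applied to $\delta^{\gamma^{-1}}$, gives a genuine supercuspidal $\pi$ with $\mathrm{Sh}(\pi)=\delta$.

Near the identity, (1) reads $\Theta_{\mathrm{Sh}(\pi)}(\exp X)=\Theta_\pi(\exp nX)$. Since $|n|_F=1$, we have $\hat\mu_{\mathcal O}(nX)=\hat\mu_{n\mathcal O}(X)$. This gives the equality of coefficients. Finally $n\mathcal O_\psi=\mathcal O_{\psi^n}$, and the bound $1$ is Shalika's theorem [Sh] for $G$. ∎

### Proof of Theorem C

For tori, both statements are the known dimension formula for genuine representations [GW, §2.1]. So assume $W\ne1$; then $n$ is odd. The hypothesis on $n$ passes to Levi subgroups and implies that $n$ is very good.

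Let $A$ be the connected centre of $G$, a split torus with cocharacter lattice $Y^W$. The isogeny $A\times G_{\rm sc}\to G$ has degree prime to $n$.

**Splitting off a Heisenberg factor.** As $n$ is odd, $\tilde a\mapsto\tilde a^{\,n}$ is an endomorphism of $\tilde A$. Its image meets $\mu_n$ trivially, because the tame cover splits over the maximal compact subgroup of $A$. The cokernel $\tilde E$ is therefore a central extension of $E=A/A^n$ by $\mu_n$.

The commutator of $\tilde E$ is given by $B_Q$ and the Hilbert symbol. For $y\in Y^W$ we have $|W|B_Q(y,y')=B_Q(y,\sum_wwy')$. So the radical of $B_Q$ modulo $n$ on $Y^W$ is $Y^W\cap Y_{Q,n}$. Thus a genuine irreducible representation $\kappa$ of $\tilde E$ has
$$\dim\kappa=[Y^W:Y^W\cap Y_{Q,n}].$$

The isogeny $A\to G/G_{\rm der}$ has degree prime to $n$, so $A\to E$ extends to a homomorphism $G\to E$. Let $\tilde G_0$ be the quotient of $\tilde G\times_E\tilde E$ by the diagonal $\mu_n$. It is a cover of $G$, and the diagonal map lifts $A$ to it.

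This lift is central. Indeed, the commutator pairing $A\times G\to\mu_n$ is trivial on $A$ and on the image of the perfect group $G_{\rm sc}$. These generate a subgroup of $G$ of index prime to $n$.

Let $\pi$ be genuine, irreducible and supercuspidal. Let $\pi_0$ be an irreducible quotient of $\pi\otimes\kappa^\vee$. It is a genuine supercuspidal representation of $\tilde G_0$. Since $\tilde A$ acts by scalars on $\pi_0$ and irreducibly on $\kappa$, the representation $\pi_0\otimes\kappa$ is irreducible. So $\pi\cong\pi_0\otimes\kappa$, and
$$\dim\mathrm{Wh}_\psi(\pi)=\dim\kappa\cdot\dim\mathrm{Wh}_\psi(\pi_0).$$

**Proof of part 1.** It remains to show that $\dim\mathrm{Wh}_\psi(\pi_0)\le1$. Let $C\subset A$ be generated by the elements $y(\varpi)$, $y\in Y^W$, and by the elements killed by a power of $n$. It embeds as a discrete subgroup of $G/G_{\rm der}$. After twisting by a character of $G$, we may assume that $\pi_0$ is trivial on $C$.

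The group $A/C$ is compact of pro-order prime to $n$. The map $(A/C)\times G_{\rm der}\to G/C$ has kernel and cokernel of order prime to $n$. The formal degree of a representation equals the sum of the formal degrees of its constituents on a subgroup of finite index, divided by the index. So Corollary 5.1 for $G_{\rm der}$ verifies the hypothesis of Proposition 6.3 for $\tilde G_0/C$.

That proposition shows that $\pi_0$ has the same local character expansion as an irreducible representation of $G$. By [Pa] and [Sh], $\dim\mathrm{Wh}_\psi(\pi_0)\le1$.

**Proof of part 2.** Any irreducible $\pi$ embeds in some $i_P\sigma$, with $\sigma$ supercuspidal on $\tilde M$. Exactness of the Whittaker functor, Rodier's heredity theorem [GW, §2.3] and part 1 give
$$\dim\mathrm{Wh}_\psi(\pi)\le[Y^{W_M}:Y^{W_M}\cap Y_{Q,n}]\le[Y:Y_{Q,n}].$$
By heredity, irreducible principal series attain the bound. ∎

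### Proof of Corollary D

Compose $\mathrm{Sh}$ with Arthur's parametrization, normalized by the Whittaker datum $\psi^n$. By (1), the function $g\mapsto\sum_\eta\Theta_{\pi(\varphi,\eta)}(\tilde g^{\,n})$ on the elliptic set is the stable character of $\varphi$. This is the asserted stability.

The formal degree formula follows from Theorem A and Beuzart-Plessis's theorem [BP] for $\mathrm{Sp}_{2r}$. In a packet of $G$, the $\psi^n$-generic member is exactly the one with $\eta=1$ [A2, At]. Theorem B then gives the last assertion. ∎
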